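\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{anysize}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\volu}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title{Viterbo's isoperimetric inequality for intrinsic volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Viterbo's conjecture, symplectic capacity, intrinsic volumes, inverse curvature flow.}

\begin{abstract}
We prove that, among centrally symmetric convex bodies in $\mathbb R^{2n}$ with a given $j$-th intrinsic volume, the Euclidean ball has the largest Hofer--Zehnder capacity whenever $j<n$. The case $j=1$ is the mean width inequality of Artstein-Avidan and Ostrover. The case $j=2n$, which we do not reach, is the symmetric Viterbo conjecture. For bodies invariant under multiplication by a primitive $k$-th root of unity, we obtain the range $j\le (1-1/k)(2n-1)-4k$. The proof rests on a Bonnet--Myers type estimate for shortest closed characteristics, which makes the normalized capacity monotone along an inverse curvature flow.
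\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\mathbb R^{2n}=\mathbb C^n$ be a convex body and let $c(X)$ be its Hofer--Zehnder capacity, that is, the least action of a closed characteristic on $\partial X$. Viterbo~\cite{viterbo} asked whether
\begin{equation}
\label{eq:viterbo}
c(X)^n\le n!\volu(X).
\end{equation}
This is true up to a factor $C^n$~\cite{amo}. For Lagrangian products, \eqref{eq:viterbo} is an isoperimetric inequality for billiard trajectories, and it contains the symmetric Mahler conjecture~\cite{ako}. Balitskiy~\cite{balitskiy} proved it when one factor is a simplex or a parallelotope; see~\cite{bmp} for further planar cases. Haim-Kislev and Ostrover~\cite{hko} then showed that \eqref{eq:viterbo} fails for a product of two pentagons.

The main question left by their example is whether \eqref{eq:viterbo} holds for centrally symmetric bodies~\cite[Question~1]{hko} and, more generally, how much symmetry is needed for it. The answer is positive for symmetric Lagrangian products~\cite{openai,tangzhang}, for circle-invariant bodies~\cite{ghr}, and for bodies in $\mathbb R^4$ invariant under the quaternion group~\cite{chaideztanny}. Inequality \eqref{eq:viterbo} also holds for smooth bodies sufficiently close to a ball in a smooth topology~\cite{ab}.

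Here we keep the class of bodies general and measure their size on the scale of intrinsic volumes. Let $B$ be the Euclidean unit ball. For $1\le j\le 2n$, define $r_j(X)$ in terms of a mixed volume by
$$
r_j(X)^j=\frac{V(X[j],B[2n-j])}{\volu (B)}.
$$
Equivalently, $X$ and $r_j(X)B$ have the same mean volume of $j$-dimensional projections. The Alexandrov--Fenchel inequalities give
\begin{equation}
\label{eq:af}
r_1(X)\ge r_2(X)\ge\ldots\ge r_{2n}(X).
\end{equation}
So we have a chain of increasingly strong statements
\begin{equation}
\label{eq:main}
c(X)\le\pi\, r_j(X)^2,\qquad j=1,\ldots,2n,
\end{equation}
each of which is an equality for Euclidean balls. The last one is \eqref{eq:viterbo}. The first one is a theorem of Artstein-Avidan and Ostrover~\cite{ao}, recently revisited by Ahn and Kerman~\cite{ahnkerman}. As far as we know, no other case of \eqref{eq:main} has been established for general symmetric bodies.

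Our first result is the lower half of this chain.

\begin{theorem}
\label{thm:central}
Let $X\subset\mathbb R^{2n}$, $n\ge2$, be a centrally symmetric convex body. Then \eqref{eq:main} holds for all $j\le n-1$.
\end{theorem}

With a symmetry of higher order, one can go further.

\begin{theorem}
\label{thm:cyclic}
Let $k\ge 2$, and let $X\subset\mathbb C^n$ be a convex body with $e^{2\pi i/k}X=X$. Then \eqref{eq:main} holds for all
$$
j\le\Bigl(1-\frac1k\Bigr)(2n-1)-4k .
$$
\end{theorem}

The Brunn--Minkowski inequality for the capacity~\cite{ao} gives $c(X)\le c\bigl(\frac12(X-X)\bigr)$, and this symmetrization preserves $r_1$. Hence Theorem~\ref{thm:central} also sharpens the mean width inequality for bodies with no symmetry at all.

\begin{corollary}
For every convex body $X\subset\mathbb R^{2n}$, $n\ge 2$,
$$
c(X)\le\pi\, r_{n-1}\Bigl(\frac{X-X}{2}\Bigr)^2\le\pi\, r_1(X)^2 .
$$
\end{corollary}

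We stress that these results do not settle the symmetric Viterbo conjecture. Their relation to it is made precise in Section~\ref{sec:volume}. Call $\alpha\in(0,1)$ \emph{admissible} for a class of bodies if, for all large $n$, inequality \eqref{eq:main} holds in this class for all $j\le\alpha\cdot 2n$. We show that the symmetric conjecture is equivalent to the admissibility of every $\alpha<1$ for symmetric bodies. Theorem~\ref{thm:central} gives every $\alpha<1/2$, and Theorem~\ref{thm:cyclic} gives every $\alpha<1-1/k$ in the corresponding class. For arbitrary convex bodies, the values of $\alpha$ close to $1$ are not admissible.

The idea of proving an isoperimetric inequality by expanding a body along an inverse curvature flow comes from the work of Guan and Li~\cite{guanli} on quermassintegrals. We use the convergence theorem of Urbas~\cite{urbas}. What has to be shown is that the capacity grows fast enough along the flow. This amounts to a curvature estimate along a shortest closed characteristic (Proposition~\ref{prop:myers}). We derive it from the second variation of Clarke's dual functional~\cite{clarke,ekeland}, much as in the proof of the Bonnet--Myers theorem, except that the test fields must be weighted by a Newton tensor. The necessary tools are prepared in Sections~\ref{sec:dual} and~\ref{sec:symmetric}, the estimate is proved in Section~\ref{sec:myers}, and the theorems are deduced in Section~\ref{sec:flow}.

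\section{Closed characteristics and the dual principle}
\label{sec:dual}

We write $\langle\cdot,\cdot\rangle$ for the real inner product of $\mathbb C^n$. Traces, orthogonal complements and orthonormal bases are all understood over $\mathbb R$. Throughout, $m=2n-1$.

Let $h=h_X$ be the support function of a convex body $X$ containing the origin in its interior. We call $X$ \emph{smooth} if $\partial X$ is $C^\infty$ and has positive curvature. In this case, for a unit vector $u$, the Hessian $R(u)=\nabla^2h(u)$ annihilates $u$. Its eigenvalues on $u^\perp$ are the $m$ principal radii of curvature at the point $\nabla h(u)\in\partial X$.

For a function $f$ on $\mathbb R/2\pi\mathbb Z$, put $\avg f=\frac1{2\pi}\int_0^{2\pi}f\,dt$ and $\|f\|^2=\avg|f|^2$. For a square integrable loop $b=\sum_{l\ne0}b_le^{ilt}$ in $\mathbb C^n$ with zero mean, set
$$
Gb=\sum_{l\ne0}\frac{b_l}{l}e^{ilt},\qquad Q(b)=\avg\langle Gb,b\rangle=\sum_{l\ne0}\frac{|b_l|^2}{l}.
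$$
The closed curve $z=Gb$ satisfies $\dot z=ib$ and encloses symplectic area $\pi Q(b)$. We use Clarke's dual principle in its parametrization-free form (see~\cite{clarke,ao,haimkislev}).

\begin{fact}
\label{fact:clarke}
The capacity equals
\begin{equation}
\label{eq:clarke}
c(X)=\pi\min\left\{\frac{(\avg h(b))^2}{Q(b)}:\ \avg b=0,\ Q(b)>0\right\}.
\end{equation}
If $X$ is smooth and $z$ is a closed characteristic of least action, in any regular positively oriented parametrization, then $b=-i\dot z$ is a minimizer.
\end{fact}

For such a characteristic, $b(t)$ is an outer normal to $X$ at $z(t)$. Consequently,
\begin{equation}
\label{eq:normal}
z=\nabla h(b),\qquad \avg h(b)=Q(b)=c(X)/\pi .
\end{equation}

Fix $k\ge2$ and $\zeta=e^{2\pi i/k}$. A loop $b$ is \emph{equivariant} if $b(t+2\pi/k)=\zeta b(t)$. This means that only the modes $l\equiv1\pmod k$ are present. In particular, an equivariant loop has zero mean. For $k=2$, the next lemma is due to Akopyan and Karasev~\cite{ak}.

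\begin{lemma}
\label{lem:equivariant}
If $X$ is smooth and $\zeta X=X$, then $\partial X$ carries an equivariant closed characteristic of least action.
\end{lemma}

\begin{proof}
Take any closed characteristic $z$ of least action, parametrized so that $h(b)$ is constant, where $b=-i\dot z$. Cut it into $k$ arcs of equal duration. Let $y_\nu$ be the chord of the $\nu$-th arc, and let $A_\nu$ be the symplectic area between this arc and its chord.

Write $y_\nu=\sum_{l=1}^{k-1}\zeta^{l\nu}\hat y_l$. The polygon formed by the chords has symplectic area
$$
\frac k4\sum_{l=1}^{k-1}\cot\frac{\pi l}{k}\,|\hat y_l|^2\le\frac14\cot\frac\pi k\,\sum_\nu|y_\nu|^2,
$$
with equality when $y_{\nu+1}=\zeta y_\nu$. Therefore, for some $\nu$,
$$
k\Bigl(A_\nu+\frac14\cot\frac\pi k\,|y_\nu|^2\Bigr)\ge\pi Q(b).
$$
Extend the $\nu$-th piece of $b$ to an equivariant loop $b'$. The left-hand side above is $\pi Q(b')$, and $h(b')$ is the same constant as $h(b)$. So $b'$ is a minimizer in \eqref{eq:clarke}, and $\avg h(b')=Q(b')$.

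The Euler--Lagrange equation says that $\nabla h(b')-Gb'$ is constant. This loop is equivariant, so it vanishes. Thus $z'=Gb'$ is a Lipschitz curve on $\partial X$ whose velocity is $i$ times the outer normal, normalized by $h(b')=\mathrm{const}$. It solves a smooth differential equation, and hence is the required characteristic.
\end{proof}

\begin{lemma}
\label{lem:second}
Let $z$ be a closed characteristic of least action on a smooth body. Put $b=-i\dot z$ and $u=b/|b|$. Then every smooth loop $v$ with zero mean satisfies
$$
\avg\frac{\langle R(u)v,v\rangle}{|b|}\ \ge\ Q(v)-\frac{(\avg\langle z,v\rangle)^2}{Q(b)} .
$$
\end{lemma}

\begin{proof}
By \eqref{eq:clarke} and \eqref{eq:normal}, we have $(\avg h(b+\varepsilon v))^2\ge Q(b)\,Q(b+\varepsilon v)$. Since $\nabla h(b)=z$, and $Gb$ differs from $z$ by a constant, the terms of order $0$ and $1$ in $\varepsilon$ agree on the two sides. Since $\nabla^2h(b)=R(u)/|b|$, the terms of order $2$ give the claim.
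\end{proof}

\section{Properties of symmetric functions}
\label{sec:symmetric}

Let $\sigma_j$ be the $j$-th elementary symmetric polynomial, and let $E_j=\sigma_j/\binom mj$ be its normalization in $m$ variables. For $1\le j\le m-1$, consider the function
$$
F=\frac{E_j}{E_{j-1}}=\frac{j}{m-j+1}\cdot\frac{\sigma_j}{\sigma_{j-1}} .
$$
We apply it to the eigenvalues of positive definite $m\times m$ matrices. The following fact is classical. Monotonicity follows from Newton's inequalities, and concavity is due to Marcus and Lopes~\cite{marcuslopes}.

\begin{fact}
\label{fact:quotient}
On the positive orthant, each quotient $\sigma_j/\sigma_{j-1}$ is concave, homogeneous of degree one, and has positive partial derivatives.
\end{fact}

Introduce the constants
\begin{equation}
\label{eq:constants}
N=m-j+1,\qquad\gamma=\frac{m-j}{j},\qquad\delta=\frac{j-1}{N},
\end{equation}
and note that $\gamma\delta<1$. For a positive definite matrix $R$, define the symmetric matrix $D=D(R)$ by
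$$
I+D=\frac mN\cdot\frac{\nabla\sigma_j(R)}{\sigma_{j-1}(R)} .
$$
Here $\nabla\sigma_j(R)$ is the Newton tensor, the gradient of $\sigma_j$ as a function on symmetric matrices. So $D$ depends smoothly on $R$ and is equivariant under orthogonal conjugation.

\begin{lemma}
\label{lem:newton}
We have $\tr D=0$, $\ -I\le D\le\delta I$, $\ \tr D^2\le m\delta$, and
\begin{equation}
\label{eq:newton}
\frac{\tr\bigl((I+D)R(I+D)\bigr)}{F(R)}\le m-\gamma\tr D^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho=(\rho_1,\ldots,\rho_m)$ be the eigenvalues of $R$, and let $\rho|a$ denote this list with $\rho_a$ deleted. Put
$$
\beta_a=\frac{\sigma_{j-1}(\rho|a)}{\sigma_{j-1}(\rho)},\qquad\beta'_a=\frac{\sigma_j(\rho|a)}{\sigma_j(\rho)} .
$$
Then $0<\beta_a\le1$, $\ \sum\beta_a=N$, and $\sum\beta_a'=N-1$. The eigenvalues of $I+D$ are $m\beta_a/N$, which proves the first two claims. The third follows by taking the trace of $(I+D)(\delta I-D)\ge0$.

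The identity $\sigma_j(\rho)=\rho_a\sigma_{j-1}(\rho|a)+\sigma_j(\rho|a)$ can be rewritten as $\rho_a\beta_a=\frac NjF\cdot(1-\beta_a')$. Hence
$$
\frac1F\sum\rho_a\beta_a^2=\frac Nj\Bigl(N-\sum\beta_a\beta_a'\Bigr).
$$
Suppose $\rho_a\ge\rho_{a'}$. Then $\rho|a$ is obtained from $\rho|a'$ by lowering one entry. So $\beta_a\le\beta_{a'}$, and by Fact~\ref{fact:quotient} also $\beta'_a/\beta_a\le\beta'_{a'}/\beta_{a'}$. Chebyshev's sum inequality for these two similarly ordered sequences, with weights $\beta_a/N$, gives
$$
\sum\beta_a\beta_a'\ge\frac{N-1}{N}\sum\beta_a^2 .
$$
Since $\frac{m^2}{N^2}\sum\beta_a^2=m+\tr D^2$, the left-hand side of \eqref{eq:newton} is at most
$$
\frac1j\Bigl(m^2-(N-1)(m+\tr D^2)\Bigr)=m-\gamma\tr D^2 . \qedhere
$$
\end{proof}

\section{Curvature along a shortest characteristic}
\label{sec:myers}

For a smooth body, we regard $F$ as a function on $\partial X$ by evaluating it at the principal radii of curvature. We write $ds$ for the Euclidean length element. The main result of this section is the following estimate, which is an equality for balls.

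\begin{proposition}
\label{prop:myers}
Let $X\subset\mathbb C^n$ be smooth, with $e^{2\pi i/k}X=X$. Assume that either
\begin{enumerate}
\item $k=2$, $n\ge 2$ and $j=n-1$; or
\item $1\le j\le(1-1/k)m-4k$.
\end{enumerate}
Then every equivariant closed characteristic $z$ of least action satisfies
$$
\int_zF\,ds\ge2c(X).
$$
\end{proposition}

We first fix a convenient parametrization. Set
$$
\theta=2\pi\Big/\int_z\frac{ds}{F},
$$
and parametrize $z$ by $dt=\theta\,ds/F$. The curve stays equivariant, because $F$ is invariant under $\zeta$. For $b=-i\dot z$ we have $|b|=F/\theta$, and $z=Gb$ since $z$ has zero mean. Both $\theta$ and the assertion are invariant under dilations of $X$, so we may assume that $\|b\|=1$. Put
$$
q=Q(b)\in(0,1].
$$
Then $\int_zF\,ds=2\pi\theta$ and $2c(X)=2\pi q$. So our goal is to prove that $\theta\ge q$.

Let $u=b/|b|$ and $R(t)=R(u(t))$. Let $D(t)$ be the matrix of Section~\ref{sec:symmetric} associated with the restriction of $R(t)$ to $u(t)^\perp$, extended to $\mathbb C^n$ by $D(t)u(t)=0$. Put
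$$
\lambda=\frac1{k-1},\qquad W=\avg\tr D^2,\qquad\Delta=\avg\|D\|_{\mathrm{op}}^2 .
$$
Lemma~\ref{lem:newton} gives
\begin{equation}
\label{eq:ranges}
0\le W\le m\delta,\qquad\Delta\le W,\qquad\Delta\le\max(1,\delta^2).
\end{equation}
Finally, consider the affine function
$$
\Phi(s)=(1-s)(m-\gamma W)+(\gamma-\lambda)W .
$$
It is strictly decreasing, because $m-\gamma W\ge m(1-\gamma\delta)>0$.

\begin{lemma}
\label{lem:upper}
We have $\Phi(\theta)\le k-1$. If $q\ge1/2$, then also $\Phi(\theta)\le3(1-q)(\delta+\Delta)$.
\end{lemma}

\begin{proof}
For $\xi\in\mathbb C^n$, consider the test loop
$$
v_\xi(t)=(I+D(t))\,e^{it}\xi .
$$
Since $D(t+2\pi/k)=\zeta D(t)\zeta^{-1}$, this loop is equivariant, and so it has zero mean. Introduce the real symmetric operators and the vector
$$
D_0=\avg\bigl(e^{-it}De^{it}\bigr),\qquad S=\avg\bigl(e^{-it}D^2e^{it}\bigr),\qquad w=\avg\bigl(e^{-it}(I+D)z\bigr).
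$$
Then $\tr D_0=0$, $\ \tr S=W$, and $\avg\langle z,v_\xi\rangle=\langle w,\xi\rangle$.

The first Fourier coefficient of $v_\xi$ is $\xi+D_0\xi$. Every other mode $l\equiv1\pmod k$ has $1/l\ge-\lambda$. Therefore,
\begin{align*}
Q(v_\xi)&\ge|\xi+D_0\xi|^2-\lambda\bigl(\|v_\xi\|^2-|\xi+D_0\xi|^2\bigr)\\
&=|\xi|^2+2\langle D_0\xi,\xi\rangle+(1+\lambda)|D_0\xi|^2-\lambda\langle S\xi,\xi\rangle .
\end{align*}
Let $\eta$ be a unit vector, to be chosen later. Let $P$ be the orthogonal projection onto $\eta^\perp$, and put $x=\langle D_0\eta,\eta\rangle$. By the Cauchy--Schwarz inequality, $\langle S\eta,\eta\rangle\ge x^2$. Summing over an orthonormal basis $\xi_1,\ldots,\xi_m$ of $\eta^\perp$, we obtain
$$
\sum_aQ(v_{\xi_a})\ge m-2x-\lambda W+\lambda x^2 .
$$
On the other hand, $R\ge0$ and $|b|=F/\theta$. So \eqref{eq:newton} gives
$$
\sum_a\avg\frac{\langle Rv_{\xi_a},v_{\xi_a}\rangle}{|b|}\le\theta\avg\frac{\tr\bigl((I+D)R(I+D)\bigr)}{F}\le\theta(m-\gamma W).
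$$
Applying Lemma~\ref{lem:second} to each $v_{\xi_a}$ and adding up, we arrive at
\begin{equation}
\label{eq:key}
\Phi(\theta)\le2x-\lambda x^2+\frac{|Pw|^2}{q}.
\end{equation}

For the first claim, choose $\eta$ so that $Pw=0$, and note that $2x-\lambda x^2\le1/\lambda=k-1$.

For the second claim, assume $q\ge1/2$. All modes of $b$ other than the first have $1/l\le1/3$. Hence $q\le|b_1|^2+\frac13(1-|b_1|^2)$, that is,
$$
1-|b_1|^2\le\tfrac32(1-q)<1 .
$$
Thus we can take $\eta=b_1/|b_1|$. Since $Db=0$ and $D\le\delta I$, we get
$$
x=\avg\langle De^{it}\eta,e^{it}\eta\rangle\le\delta\,\bigl\|e^{it}\eta-|b_1|\,b\bigr\|^2=\delta\,(1-|b_1|^2)\le\tfrac32\,\delta\,(1-q).
$$
The first Fourier coefficient of $z$ is $b_1$, which is annihilated by $P$. Using $Db=0$ once more, we find $Pw=P\avg\bigl(e^{-it}D(z-qb)\bigr)$. Moreover, $\|z\|\le\|b\|=1$ and $\avg\langle z,b\rangle=q$. Therefore,
$$
\frac{|Pw|^2}{q}\le\frac{\Delta\,\|z-qb\|^2}{q}\le\Delta\,\frac{1-q^2}{q}\le3\Delta(1-q).
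$$
It remains to substitute the last two estimates into \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:myers}]
Suppose that $\theta<q$, and put $e=1-q\ge0$. Then $\Phi(\theta)>\Phi(1-e)$. We show that this contradicts Lemma~\ref{lem:upper}.

\emph{Case (1).} Here
$$
\lambda=1,\qquad\gamma=\frac n{n-1},\qquad\delta=\frac{n-2}{n+1},\qquad1+\delta=\frac m{n+1}.
$$
By \eqref{eq:ranges}, $\Delta\le1$. We claim that
\begin{equation}
\label{eq:lower1}
\Phi(1-s)\ge3(1+\delta)s\qquad\text{for }0\le s\le1/2 .
\end{equation}
The left-hand side is affine in $W\in[0,m\delta]$, so it suffices to check the two endpoints. At $W=0$ it equals $ms\ge\frac{3m}{n+1}s$. At $W=m\delta$ it equals
$$
\frac{m^2}{n^2-1}\,s+\frac{m(n-2)}{n^2-1}\ \ge\ \frac{m(4n-5)}{n^2-1}\,s\ \ge\ \frac{3m}{n+1}\,s .
$$
This proves \eqref{eq:lower1}.

If $e\ge1/2$, then $\Phi(\theta)>\Phi(1/2)\ge3/2$, contrary to the first bound of Lemma~\ref{lem:upper}. If $e<1/2$, then $\Phi(\theta)>3(1+\delta)e$, contrary to the second bound.

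\emph{Case (2).} Here $\delta\le k-1$ and $m\ge4k$. Put
$$
\varepsilon=\frac{\gamma-\lambda}{4(1+\gamma)}=\frac{1+\lambda}{4m}\Bigl(\bigl(1-\tfrac1k\bigr)m-j\Bigr).
$$
The first expression shows that $\varepsilon\le1/4$, and the second shows that $\varepsilon\ge k/m$. For $0\le s\le\varepsilon$, we have
$$
\Phi(1-s)\ge s(m-\gamma W)+4s(1+\gamma)W\ge s(m+4W).
$$
If $e\ge\varepsilon$, then $\Phi(\theta)>\varepsilon m\ge k$, contrary to the first bound of Lemma~\ref{lem:upper}. If $e<\varepsilon$, then $q>1/2$ and, by \eqref{eq:ranges},
$$
\Phi(\theta)>e(m+4W)\ge3e(\delta+\Delta),
$$
contrary to the second bound.
\end{proof}

\begin{remark}
\label{rem:threshold}
For $k=2$, the proposition is false when $j>n$, so this argument cannot pass the middle dimension. Indeed, take the ellipsoid with semiaxes $1,1$ in the first complex coordinate and $a,1/a$ in each of the others, where $a\ne1$. Its capacity is $\pi$, and the unit circle in the first coordinate is a characteristic of least action. Along this circle the principal radii are $1$, $a^2$ and $a^{-2}$, the last two with multiplicity $n-1$. Hence $E_n=E_{n-1}$, and Newton's inequalities give $E_j/E_{j-1}<1$ for $j>n$.
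\end{remark}

\section{Proofs of the isoperimetric inequalities}
\label{sec:flow}

We need the following theorem of Urbas~\cite[Theorem~1.1]{urbas}.

\begin{fact}
\label{fact:urbas}
Let $m\ge2$, and let $f$ be a smooth positive symmetric function on $(0,\infty)^m$ with $f(1,\ldots,1)=1$. Assume that $f$ is homogeneous of degree one and has positive partial derivatives, and that both $f(\rho)$ and $1/f(\rho_1^{-1},\ldots,\rho_m^{-1})$ are concave. Then, for every smooth convex body $X_0\subset\mathbb R^{m+1}$, the equation
$$
\partial_\tau h_\tau(u)=f(R_\tau(u)),\qquad|u|=1,
$$
has a unique smooth solution for all $\tau\ge0$. This solution consists of support functions of smooth convex bodies $X_\tau$, and $e^{-\tau}X_\tau$ converges to a Euclidean ball as $\tau\to\infty$.
\end{fact}

The function $f=E_j/E_{j-1}$ satisfies these assumptions by Fact~\ref{fact:quotient}, because its dual function is $E_{m-j+1}/E_{m-j}$.

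We also recall two standard formulas for mixed volumes~\cite[Chapter~5]{schneider}. With averages taken over the unit sphere, any smooth family of smooth bodies satisfies
\begin{equation}
\label{eq:minkowski}
r_j^j=\avg_uE_j(R),\qquad\frac{d}{d\tau}\,r_j^j=j\avg_u\bigl(E_{j-1}(R)\,\partial_\tau h\bigr).
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:central} and~\ref{thm:cyclic}]
In Theorem~\ref{thm:central} we may translate $X$ so that $X=-X$, and by \eqref{eq:af} it is enough to treat $j=n-1$. Thus in both theorems $\zeta X=X$, and the pair $(k,j)$ is as in Proposition~\ref{prop:myers}. Both sides of \eqref{eq:main} are continuous in the Hausdorff metric, and $X$ is a limit of smooth $\zeta$-invariant bodies. So we may assume that $X$ is smooth.

Run the flow of Fact~\ref{fact:urbas} with $f=F$ and $X_0=X$. By uniqueness, all the bodies $X_\tau$ are $\zeta$-invariant. By \eqref{eq:minkowski}, we have $\frac d{d\tau}r_j^j=j\,r_j^j$, that is,
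$$
r_j(X_\tau)=e^\tau r_j(X).
$$

Now fix $\tau>0$. Use Lemma~\ref{lem:equivariant} to choose an equivariant characteristic $z$ of least action on $\partial X_\tau$, and let $b=-i\dot z$. By Fact~\ref{fact:clarke}, the smooth function
$$
g(\tau')=\frac{\pi\,(\avg h_{\tau'}(b))^2}{Q(b)}
$$
satisfies $g(\tau')\ge c(X_{\tau'})$, with equality at $\tau'=\tau$. By \eqref{eq:normal} and Proposition~\ref{prop:myers},
$$
g'(\tau)=2\pi\avg\bigl(|b|\,F\bigr)=\int_zF\,ds\ge2c(X_\tau).
$$
It follows that
$$
\liminf_{\tau'\uparrow\tau}\frac{c(X_\tau)-c(X_{\tau'})}{\tau-\tau'}\ge2c(X_\tau).
$$
So the continuous function $e^{-2\tau}c(X_\tau)$ has a nonnegative lower left Dini derivative at every $\tau>0$, and hence is nondecreasing. Therefore the ratio $c(X_\tau)/r_j(X_\tau)^2$ is nondecreasing as well. This ratio is invariant under dilations, and it tends to its value $\pi$ on a ball. We conclude that $c(X)\le\pi\,r_j(X)^2$.
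\end{proof}

\section{Comparison with Viterbo's conjecture}
\label{sec:volume}

A counterexample to \eqref{eq:viterbo} spoils a fixed proportion of the inequalities \eqref{eq:main} in high dimensions. To see this, we use symplectic $2$-products, as in~\cite{pproducts}.

\begin{proposition}
\label{prop:top}
Suppose that a convex body $Y\subset\mathbb R^{2\ell}$ violates \eqref{eq:viterbo}. Then there is $\varepsilon>0$ with the following property. For every $n\ge\ell$, some convex body $X\subset\mathbb R^{2n}$ violates \eqref{eq:main} for all $j\ge(1-\varepsilon)2n$. If $\zeta Y=Y$, then $X$ can be chosen with $\zeta X=X$.
\end{proposition}

\begin{proof}
Scale $Y$ so that $c(Y)=\pi$. Then $\beta=r_{2\ell}(Y)<1$. We may assume that $Y$ contains a ball of radius $\rho\le1$ centered at the origin; if $\zeta Y=Y$, no translation is needed for this. Let $M=\lfloor n/\ell\rfloor$, and let $\|\cdot\|_Y$ be the gauge with unit body $Y$. Define
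$$
X=\bigl\{(y_1,\ldots,y_M,y_0)\in(\mathbb C^\ell)^M\times\mathbb C^{n-M\ell}:\ \|y_1\|_Y^2+\ldots+\|y_M\|_Y^2+|y_0|^2\le1\bigr\}.
$$
This body inherits the symmetry of $Y$ and contains $\rho B$.

The function $h_X^2$ is the sum of the squared support functions $h_a^2$ of the factors. Let $b$ be a loop with zero mean and components $b^{(a)}$. Minkowski's integral inequality and Fact~\ref{fact:clarke} give
$$
(\avg h_X(b))^2\ge\sum_a\bigl(\avg h_a(b^{(a)})\bigr)^2\ge\sum_aQ(b^{(a)})=Q(b).
$$
Thus $c(X)\ge\pi$.

Next, $\int e^{-\|x\|_X^2}dx=\pi^nr_{2n}(X)^{2n}$, and this integral factors. So $r_{2n}(X)^{2n}=\beta^{2\ell M}\le\beta^n$. Since $B\subset\rho^{-1}X$, the monotonicity of mixed volumes gives
$$
r_j(X)^j\le\rho^{-(2n-j)}\,r_{2n}(X)^{2n}\le\bigl(\rho^{-2\varepsilon}\beta\bigr)^n\qquad\text{for }j\ge(1-\varepsilon)2n .
$$
The right-hand side is less than $1$ when $\varepsilon$ is small enough.
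\end{proof}

Together with \eqref{eq:af}, this proves the equivalence announced in the introduction: inequality \eqref{eq:viterbo} holds for all centrally symmetric convex bodies if and only if every $\alpha<1$ is admissible for them.

Applied to the pentagon product of~\cite{hko}, Proposition~\ref{prop:top} shows that without symmetry \eqref{eq:main} fails in a top range of $j$. In particular, it fails for the surface area in all large dimensions. The lower range is not covered by our proof, since without symmetry the loops $v_\xi$ need not have zero mean.

\begin{question}
Is some $\alpha>0$ admissible for the class of all convex bodies? If so, what is the supremum of such $\alpha$?
\end{question}

\end{document}
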